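\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Qb{\overline{\mathbb Q}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\title[Common preperiodic points and common zeros of iterates]
{A uniform bound for common preperiodic points and common zeros of iterates in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P30, 37P55, 14G40}
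\keywords{arithmetic dynamics, common zeros, common preperiodic points, dynamical Manin--Mumford problem, adelic line bundles}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be endomorphisms of $\P^N_\C$ of degree at least two whose sets of preperiodic points differ. We prove that one hypersurface, of degree bounded in terms of $N$, $\deg f$ and $\deg g$, contains all their common preperiodic points and, for every rational map $c$, all solutions of $f^m(x)=g^n(x)=c(x)$ with $m$ and $n$ large. This establishes the DeMarco--Krieger--Ye uniformity statement in every dimension. The main tool is a height inequality, with no additive constant, for nef adelic line bundles which need not be big.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background.}
Following the estimate of Bugeaud, Corvaja and Zannier \cite{BCZ03} for integers, Ailon and Rudnick \cite{AR04} showed that $\gcd(a^n-1,b^n-1)$ has bounded degree when $a,b\in\C[x]$ are nonconstant and multiplicatively independent. Hsia and Tucker \cite{HT17} replaced powers by iterates and studied the equation
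\begin{equation}\label{eq:zeros}
f^m(x)=g^n(x)=c(x).
\end{equation}
Suppose that $f$ and $g$ are compositionally independent polynomials of degree at least two, and that $c$ is an iterate of neither. They proved that only finitely many $x$ solve \eqref{eq:zeros} for some $m$ and $n$. Noytaptim and Zhong \cite{NZ24a} extended this to rational functions. In higher dimension one asks whether the solutions can be Zariski dense \cite[Question 19]{HT17}, and several cases are treated in \cite{NZ24b}.

Solutions of \eqref{eq:zeros} with large exponents have small canonical height for both maps. The problem is therefore closely tied to the set $\Prep(f)\cap\Prep(g)$ of common preperiodic points. Baker and DeMarco \cite{BD11} proved that on $\P^1$ this set is finite unless $\Prep(f)=\Prep(g)$. Yuan and Zhang \cite{YZ17} proved the corresponding non-density theorem in every dimension.

DeMarco, Krieger and Ye \cite[Conjecture 1.4]{DKY22} conjectured that on $\P^1$ the finite set has size bounded in terms of the degree alone. This was proved for one-parameter families by Mavraki and Schmidt \cite{MS22}, for a Zariski open set of pairs by DeMarco and Mavraki \cite{DM24}, and for polynomials by Gong and Yap \cite{GY26}. The full conjecture was recently settled by Ji and Yap \cite{JY26} and by DeMarco and Mavraki \cite{DM26}. These proofs depend on rigidity theorems for equilibrium measures in dimension one. In higher dimension, Gauthier and Taflin \cite{GT26} bound the number of preperiodic points of a \emph{general} regular polynomial map which lie on a subvariety of given degree, outside an exceptional hypersurface.

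\subsection{Statement of main results.}
The results above leave the following question.

\begin{question}\label{qu:main}
Let $f$ and $g$ be endomorphisms of $\P^N$ with $\Prep(f)\neq\Prep(g)$. Is the non-density of their common preperiodic points uniform in $f$ and $g$? Is the same true of the solutions of \eqref{eq:zeros} with large exponents?
\end{question}

We show that both answers are positive, with no genericity assumption on the maps.

\begin{thm}\label{thm:main}
For $N\geq1$ and $d\geq2$ there is an integer $B=B(N,d)$ with the following property. Let $f$ and $g$ be endomorphisms of $\P^N_\C$, of degrees between $2$ and $d$, such that $\Prep(f)\neq\Prep(g)$. Then there is a hypersurface $Y\subset\P^N_\C$ of degree at most $B$ such that:
\begin{enumerate}
\item $Y$ contains $\Prep(f)\cap\Prep(g)$;
\item for every rational map $c:\P^N\dashrightarrow\P^N$ there is an $n_0$ such that $Y$ contains every solution of \eqref{eq:zeros} with $m,n\geq n_0$.
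\end{enumerate}
\end{thm}

The hypersurface does not depend on $c$, although $n_0$ depends on $f$, $g$ and $c$. If $c$ is an iterate of neither map, then the solutions with $\min(m,n)<n_0$ lie in a proper closed subset, so the full set of solutions is not Zariski dense. For $N=1$, compositional independence implies $\Prep(f)\ne\Prep(g)$ by \cite{BHPT}. We do not study this implication for $N\geq2$.

For $N\geq 2$ one cannot expect finiteness. The maps $(x^2,y^2)$ and $(x^2,y^2-1)$ have different preperiodic points, yet they share $(\zeta,0)$ for every root of unity $\zeta$.

Theorem \ref{thm:main} follows from a statement about small points on arbitrary subvarieties. For $f$ and $g$ defined over $\Qb$, let $\ov L_f$ and $\ov L_g$ be the canonical adelic metrizations of $\mathcal O(1)$. For an irreducible subvariety $Z\subset\P^N_{\Qb}$ put
$$\hat h_{f,g}(Z)=(\ov L_f+\ov L_g)^{\dim Z+1}\cdot Z.$$
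For a point this is $\hat h_f+\hat h_g$. By Zhang's inequalities \cite{Zh95}, $\hat h_{f,g}(Z)=0$ if and only if the points of height less than $\epsilon$ are Zariski dense in $Z$ for every $\epsilon>0$.

\begin{thm}\label{thm:zhang}
Given $N$, $d$ and $D$, there are $\epsilon>0$ and $B\geq1$ with the following property. Let $f$ and $g$ be endomorphisms of $\P^N_{\Qb}$ of degrees between $2$ and $d$, possibly equal, and let $Z$ be an irreducible subvariety of degree at most $D$. Then some form of degree $B$ vanishes on
$$\{x\in Z(\Qb):\ \hat h_f(x)+\hat h_g(x)<\epsilon\,\hat h_{f,g}(Z)\}$$
without vanishing identically on $Z$.
\end{thm}

The closest earlier result is the quantitative Zhang inequality of Mavraki and Yap \cite{MY25}, as stated in \cite[\S2]{JY26}. It gives such a conclusion when $\hat h_f(Z)\geq\delta\max\{h(f),1\}$, with constants depending on $\delta$. No such lower bound holds in general. For instance, $f(z)=z^2$ and $g(z)=az^2$ satisfy $\hat h_{f,g}(\P^1)=2h(a)$, which can be positive and arbitrarily small. Theorem \ref{thm:zhang} needs no lower bound.

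\begin{cor}\label{cor:MM}
Given $N$, $d$ and $D$, there is a $B'$ such that, for all $f$, $g$ and $Z$ as in Theorem \ref{thm:zhang}, the set $Z\cap\Prep(f)\cap\Prep(g)$ is covered by at most $B'$ irreducible subvarieties $Y_i\subset Z$ with $\deg Y_i\leq B'$ and $\hat h_{f,g}(Y_i)=0$.
\end{cor}

Taking $f=g$, a curve of positive canonical height contains a uniformly bounded number of preperiodic points. More generally, wherever the dynamical Bogomolov conjecture identifies the subvarieties of height zero, the uniform dynamical Manin--Mumford statement over $\Qb$ follows. We do not classify those subvarieties here, and our constants are not effective.

All of this rests on a comparison of heights that involves no dynamics. We use the adelic line bundles of Yuan and Zhang \cite{YZ26}.

\begin{defn}\label{def:nu}
Let $\ov L$ be a nef adelic line bundle on a quasi-projective variety $W$ of dimension $n$ over $\Qb$. Its \emph{arithmetic numerical dimension} $\nu(\ov L)$ is the largest $k\in\{0,\dots,n+1\}$ such that $\ov L^k\cdot\ov L_1\cdots\ov L_{n+1-k}>0$ for some nef adelic line bundles $\ov L_i$ on a dense open subset of $W$.
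\end{defn}

\begin{thm}\label{thm:height}
Let $\ov L$ and $\ov M$ be nef adelic line bundles on $W$ with $\nu(\ov L+\ov M)=\nu(\ov L)$. Then there are a constant $C>0$ and a dense Zariski open set $U\subset W$ such that
$$h_{\ov M}(x)\leq C\,h_{\ov L}(x)\qquad\text{for all }x\in U(\Qb).$$
\end{thm}

When $\nu(\ov L)=n+1$, the bundle $\ov L$ is big and this is the height inequality of \cite[\S5.3]{YZ26}. In Theorem \ref{thm:height}, neither $\ov L$ nor its geometric part has to be big, and the points of $\ov L$-height zero may be Zariski dense.

\subsection{Proof strategy.}
As in \cite{DGH21}, \cite{GGK21} and \cite{DM24}, we obtain uniformity from a height inequality on a fibre power of a family. In those works an essential step is to prove that the fibre power is non-degenerate. We avoid this step. The difference between the dimension of the $m$-th fibre power and the numerical dimension of its line bundle is an integer bounded below, so it is minimal for some $m$. For that $m$, adding the bundle which measures the heights of the fibres does not raise the numerical dimension, and Theorem \ref{thm:height} applies.

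To prove Theorem \ref{thm:height}, suppose that $\ov L-\tau\ov M$ has negative height at a point $x$, where $\tau>0$ is small. Yuan's arithmetic Siu inequality \cite{Yu08} gives small sections of slight perturbations of this bundle. A Schwarz lemma shows that they vanish to high order at $x$. Some component of the zero divisor then passes through $x$ and is asymptotically as degenerate as $W$, so the construction can be repeated on it. The dimension drops each time, which ends in a contradiction. This repeated cutting is modelled on the descents used in transcendence theory, such as \cite{Ph86}. We need the Schwarz lemma to be uniform over singular subvarieties, and we prove it by intersection theory.

Finally, we pass from $\Qb$ to $\C$ by specialization. The estimate showing that solutions of \eqref{eq:zeros} have small height is that of \cite{HT17} and \cite{NZ24a}.

\section{Preliminaries}

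\subsection{Adelic line bundles.}
Unless $\C$ is mentioned, varieties are integral and quasi-projective over $\Qb$, subvarieties are closed, and points are $\Qb$-points. Each object is defined over a number field $K$, which we enlarge when necessary. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. A quantity indexed by $v$ takes the same value at all places above $v$. Intersection numbers are divided by $[K:\Q]$.

We allow adelic line bundles to have rational coefficients. A section is \emph{small} if its norm is at most $1$ everywhere, at every place. Sums and pullbacks of nef bundles are nef.

\begin{prop}\label{prop:YZ}
{\rm(\cite[Proposition 4.1.1, Theorem 5.2.2]{YZ26})}
Let $Z$ be a variety of dimension $j$, and let $\ov L,\ov M,\ov L_0,\dots,\ov L_j$ be nef adelic line bundles on $Z$.
\begin{enumerate}
\item[(i)] The number $\ov L_0\cdots\ov L_j\cdot Z$ is nonnegative, symmetric and multilinear. It is unchanged on passing to a dense open subset. For $j=0$ it is the height.
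\item[(ii)] If $j\geq1$ and $s$ is a nonzero small section of $\ov L-\ov M$, then
$$\ov L_1\cdots\ov L_j\cdot\dv(s)\leq\ov L_1\cdots\ov L_j\cdot(\ov L-\ov M)\cdot Z.$$
\item[(iii)] If $\ov L^{j+1}\cdot Z>(j+1)\,\ov L^j\cdot\ov M\cdot Z$, then a positive multiple of $\ov L-\ov M$ has a nonzero small section.
\end{enumerate}
\end{prop}

On projective models, (ii) follows from the induction formula for intersection numbers. It passes to the limit because $s$ is a small section of the approximating models once an arbitrarily small multiple of a boundary divisor is added. We often use the following consequence. If a positive multiple of $\ov L-\ov M$ has a nonzero small section on $Z$, then replacing a factor $\ov M$ by $\ov L$ in a product of nef bundles on $Z$ does not decrease the product.

\begin{prop}\label{prop:deligne}
{\rm(\cite[Theorem 4.1.3, Lemma 4.6.1]{YZ26})}
Let $\pi:X\to T$ be a flat projective morphism with integral fibres of dimension $e$, where $T$ is a normal variety of dimension $n$. For $\ov L$ nef on $X$, the Deligne pairing $\ov M=\langle\ov L,\dots,\ov L\rangle$ of $e+1$ copies of $\ov L$ is nef on $T$. It commutes with base change to normal varieties, so that $h_{\ov M}(t)=\ov L^{e+1}\cdot X_t$. For nef $\ov L_1,\dots,\ov L_n$ on $T$,
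$$\ov M\cdot\ov L_1\cdots\ov L_n=\ov L^{e+1}\cdot\pi^*\ov L_1\cdots\pi^*\ov L_n.$$
\end{prop}

\begin{lem}\label{lem:orth}
Let $Z$ be a normal projective variety of dimension $j\geq1$. Let $\ov G=(G,(\phi_v))$ be a difference of nef adelic divisors on $Z$ whose Green functions $\phi_v$ are nonnegative, and let $\ov R,\ov Q$ be nef. Suppose that $\ov R$ has a section whose $v$-adic norm equals a constant $e^{\lambda_v}$ on $\{\phi_v>0\}$, where almost all $\lambda_v$ are zero. Then
$$\ov G\cdot\ov R\cdot\ov Q^{j-1}=-\Big(\sum_vn_v\lambda_v\Big)\,(Q^{j-1}\cdot G).$$
\end{lem}

\begin{proof}
By the induction formula \cite{CT09}, the left side equals
$$\ov R\cdot\ov Q^{j-1}\cdot G+\sum_vn_v\int\phi_v\;c_1(\ov R)_v\,c_1(\ov Q)_v^{j-1}.$$
These measures depend only locally on the metrics (see \cite{CD12} for finite $v$). They therefore vanish on the open set $\{\phi_v>0\}$, and the integrals are zero. That open set contains the support of $G$, so $\ov R$ restricts to the trivial bundle with constant norms $e^{\lambda_v}$ on each component of $G$. This gives the formula.
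\end{proof}

\subsection{Green functions on affine varieties.}\label{sec:affine}
Let $\ov L$ and $\ov M$ be nef on a variety $W$ of dimension $n$. After shrinking $W$, we may assume that it is closed in $\A^r$, with coordinates $y_1,\dots,y_r$, and that the underlying line bundles are trivial. Write $\|y\|_v=\max_i|y_i|_v$.

The bundle $\ov L$ is then given by continuous Green functions $\phi_{\ov L,v}=-\log\|1\|_v$ on $W(\C_v)$. A small section of $k\ov L$ on a subvariety is a regular function $s$ with $\log|s|_v\leq k\phi_{\ov L,v}$ for all $v$. An adelic divisor which is trivial on a quasi-projective model is bounded by a multiple of a boundary divisor. Hence there are a finite set $S$ of places, containing the archimedean ones, and a constant $C$ such that
\begin{equation}\label{eq:growth}
|\phi_{\ov L,v}|+|\phi_{\ov M,v}|\leq C\big(\mathbf 1_S(v)+\log^+\|y\|_v\big)\qquad\text{for all }v.
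\end{equation}

Take $C$ to be a positive integer. Let $\ov H_0$ have Green functions $C\,\mathbf 1_S(v)$, let $\ov H_i$ have Green functions $C\log^+|y_i|_v$ for $1\leq i\leq r$, and put
$$\ov A=\ov H_0+\ov H_1+\dots+\ov H_r.$$
These bundles are nef, and $h_{\ov A}\geq1$. They have three further properties.
\begin{enumerate}
\item[(A1)] The Green functions of $\ov A$ are at least those of $\ov L$, of $\ov M$, of $\ov L+\ov M$, and of any sum of distinct $\ov H_i$.
\item[(A2)] On any subvariety, a product of nef bundles containing some $\ov H_i$ twice is zero. This follows from the projection formula, since $\ov H_0$ comes from $\Spec K$, and $\ov H_i$ for $i\geq1$ comes from a bundle on $\P^1$ of self-intersection zero.
\item[(A3)] A subvariety $Z$ of dimension $j$ satisfies $\ov A^{j+1}\cdot Z\geq\ov H_0\cdot\ov A^j\cdot Z\geq\deg Z$, where $\deg Z$ is the degree of its closure in $\P^r$.
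\end{enumerate}

Let $\ov L_1$ be nef on a dense open subset of $W$. By (A3) and Proposition \ref{prop:YZ}(iii), a multiple of $k\ov A-\ov L_1$ has a nonzero small section when $k$ is large. So in Definition \ref{def:nu} we may take every $\ov L_i$ to be $\ov A$.

\subsection{Dynamical heights.}
A family $(f_t)_{t\in T}$ of endomorphisms of $\P^N$ of degree at least two determines a nef adelic line bundle $\ov L_f$ on $T\times\P^N$, whose restriction to each fibre is $\ov L_{f_t}$ \cite[Theorem 6.1.1]{YZ26}. The height $\hat h_{f_t}$ vanishes exactly on $\Prep(f_t)$.

If $T$ is affine, let $h_T$ be $1$ plus the Weil height in a fixed closed embedding in affine space. By \cite[Theorem 3.1]{CS93}, there is a constant $C$ with
\begin{equation}\label{eq:CS}
|\hat h_{f_t}(x)-h(x)|\leq C\,h_T(t)\qquad\text{for all }t\text{ and }x.
\end{equation}

\begin{thm}\label{thm:YZ17}
{\rm(\cite{Fa03}, \cite{YZ17})}
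Let $f$ and $g$ be endomorphisms of $\P^N_{\Qb}$ of degree at least two. Then $\Prep(f)$ is Zariski dense. If $\Prep(f)\cap\Prep(g)$ is Zariski dense, then $\Prep(f)=\Prep(g)$.
\end{thm}

\subsection{Multiplicities.}
We write $\mult_xZ$ for the multiplicity of a variety $Z\subset\A^r$ at a point $x$. It is zero if $x\notin Z$, it is at most $\deg Z$, and we extend it linearly to cycles.

Suppose that $\pi:Z'\to Z$ is proper and surjective, that $\dim Z'=j\geq1$, and that $E=\pi^{-1}(x)$ is a Cartier divisor. Then \cite[\S4.3]{Fu98} and the projection formula give
\begin{equation}\label{eq:mult}
(-E)^{j-1}\cdot E=\mult_x(\pi_*Z').
\end{equation}

\section{Proof of Theorem \ref{thm:height}}

We keep the notation of \S\ref{sec:affine} and set $\ell=n+1-\nu(\ov L)$. The first lemma says that, away from a proper closed subset, no subvariety is more degenerate than $W$.

\begin{lem}\label{lem:open}
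There are a set $I\subset\{0,\dots,r\}$ with $|I|=\ell$, a dense open set $U\subset W$ and a constant $\kappa>0$ such that, with $\ov H=\sum_{i\in I}\ov H_i$:
\begin{enumerate}
\item[(i)] $h_{\ov L}+h_{\ov H}\geq\kappa\,h_{\ov A}$ on $U$;
\item[(ii)] every subvariety $Z$ of dimension $j\geq\ell-1$ which meets $U$ satisfies
$$\ov L^{j+1-\ell}\cdot\ov A^{\ell}\cdot Z\geq\kappa\,\ov A^{j+1}\cdot Z.$$
\end{enumerate}
\end{lem}

\begin{proof}
Expand $\ov L^{n+1-\ell}\cdot\ov A^\ell>0$. By (A2), there is a set $I$ of size $\ell$ with $\ov L^{n+1-\ell}\cdot\prod_{i\in I}\ov H_i>0$. Thus $(\ov L+\ov H)^{n+1}>0$. By Proposition \ref{prop:YZ}(iii), for a small rational $\kappa_0\in(0,1)$ some multiple of $\ov L+\ov H-\kappa_0\ov A$ has a nonzero small section. Let $U$ be the set where this section does not vanish, and put $\kappa=(\kappa_0/2)^{n+1}$. Then (i) holds.

If $Z$ meets $U$, the section is nonzero on $Z$. Hence
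$$\kappa_0^{j+1}\,\ov A^{j+1}\cdot Z\leq(\ov L+\ov H)^{j+1}\cdot Z=\sum_i\binom{j+1}{i}\,\ov L^{j+1-i}\cdot\ov H^i\cdot Z.$$
The terms with $i>\ell$ vanish by (A2). For $i\leq\ell$, (A1) gives $\ov L^{j+1-i}\cdot\ov H^i\cdot Z\leq\ov L^{j+1-\ell}\cdot\ov A^\ell\cdot Z$. This proves (ii).
\end{proof}

Next comes the Schwarz lemma. Fix $x\in\A^r(K)$ and real numbers $\rho_v\geq0$ and $\mu_v$, almost all zero, such that
$$\theta:=-\sum_vn_v\mu_v>0.$$
Define
\begin{equation}\label{eq:pq}
q_v=\log\|y-x\|_v+\rho_v,\qquad p_v=\max\{q_v,0\}.
\end{equation}
Let $\ov P$ be the adelic line bundle with Green functions $p_v$.

\begin{lem}\label{lem:schwarz}
Let $Z\subset\A^r$ be a subvariety of dimension $j\geq1$ through $x$, and let $s$ be a nonzero regular function on $Z$. Suppose that, for some positive integers $k$ and $b$,
\begin{equation}\label{eq:small}
\log|s|_v\leq k\mu_v+b\,p_v\qquad\text{on }Z(\C_v)\text{, for all }v.
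\end{equation}
Then $\ov P^{j+1}\cdot Z>0$, and
$$\mult_x\dv(s)\geq\frac{k\theta\,(\mult_xZ)^2}{4\,\ov P^{j+1}\cdot Z}.$$
\end{lem}

\begin{proof}
We may assume that $x=0$. Fix a positive integer $a$ and put
$$u_v=\max\{\log|s|_v-k\mu_v,\ a\,q_v+b\,p_v\}.$$
Note that $aq_v+bp_v$ is the maximum of $\log|y^\gamma|_v+|\gamma|\rho_v$ over the monomials $y^\gamma$ with $a\leq|\gamma|\leq a+b$. So each of $p_v$, $q_v$ and $u_v$ has the form
$$\max_i\big(\log|w_i|_v+c_{i,v}\big),$$
where the $w_i$ are finitely many nonzero functions on $Z$ and $\sum_vn_vc_{i,v}\geq0$ for every $i$.

Choose a normal projective variety $Z'$, with a birational morphism to the closure of $Z$ in $\P^r$, on which these three systems of functions define morphisms. Then $p_v$, $q_v$ and $u_v$ are the Green functions of adelic divisors $\ov P$, $\ov Q$ and $\ov R$ on $Z'$. Their metrics are semipositive, and their heights are nonnegative by the product formula. Hence they are nef. Set
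$$\ov E=\ov P-\ov Q,\qquad\ov G=\ov R-a\ov Q-b\ov P.$$
The divisor $E$ is the scheme-theoretic inverse image of $x$, and its Green functions are $\max\{-q_v,0\}$. Comparing Green functions and using \eqref{eq:small}, we get
\begin{equation}\label{eq:sandwich}
0\leq\ov G\leq a\ov E.
\end{equation}

\noindent\textbf{Step I.} We bound $Q^{j-1}\cdot G$ from above. Where the Green function of $\ov G$ is positive, $u_v=\log|s|_v-k\mu_v$, so the section $s$ of $\ov R$ has constant norm $e^{k\mu_v}$. Where the Green function of $\ov E$ or of $\ov G$ is positive, $p_v=0$, so the section $1$ of $\ov P$ has norm $1$. Lemma \ref{lem:orth} gives
$$\ov G\cdot\ov R\cdot\ov Q^{j-1}=k\theta\,(Q^{j-1}\cdot G),\qquad
\ov E\cdot\ov P\cdot\ov Q^{j-1}=\ov G\cdot\ov P\cdot\ov Q^{j-1}=0.$$
In particular $\ov E\cdot\ov G\cdot\ov Q^{j-1}=-\ov G\cdot\ov Q^j\leq0$. Now \eqref{eq:sandwich} and the identity $\ov R=\ov G+a\ov Q+b\ov P$ yield
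$$k\theta\,(Q^{j-1}\cdot G)\leq a\,\ov E\cdot\ov R\cdot\ov Q^{j-1}\leq a^2\,\ov E\cdot\ov Q^j.$$
Since $\ov Q$ is nef and $\ov Q\leq\ov P$, we have $\ov E\cdot\ov Q^j\leq\ov P\cdot\ov Q^j\leq\ov P^{j+1}\cdot Z$. Therefore
\begin{equation}\label{eq:upper}
Q^{j-1}\cdot G\leq\frac{a^2}{k\theta}\,\ov P^{j+1}\cdot Z.
\end{equation}

\noindent\textbf{Step II.} We bound the same number from below. On the part of $Z'$ above $Z$, write the divisor of $s$ as $F+F'$, where $F$ is supported in $E$ and no component of $F'$ lies in $E$. Near $E$ we have $Q=-E$, so $Q^{j-1}\cdot E=\mult_xZ$ by \eqref{eq:mult}.

We claim that $Q^{j-1}\cdot F=\mult_x\dv(s)$. For $j=1$ both sides are the order of $s$ at $x$. For $j\geq2$, the divisor $F+F'$ is principal near $E$, so $Q^{j-2}\cdot E\cdot(F+F')=0$. Thus
$$Q^{j-1}\cdot F=(-E)^{j-2}\cdot E\cdot F'.$$
The cycle $F'$ pushes forward to $\dv(s)$ on $Z$. Applying \eqref{eq:mult} to its components proves the claim.

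By the definition of $u_v$, the coefficient of $G$ along a component of $E$ is the positive part of the coefficient of $aE-F$. Hence $G\geq aE-F$. As $Q$ is nef,
\begin{equation}\label{eq:lower}
Q^{j-1}\cdot G\geq a\mult_xZ-\mult_x\dv(s).
\end{equation}

\noindent\textbf{Step III.} Together, \eqref{eq:upper} and \eqref{eq:lower} give
$$\mult_x\dv(s)\geq a\mult_xZ-\frac{a^2}{k\theta}\,\ov P^{j+1}\cdot Z.$$
Replacing $(s,k,b)$ by $(s^i,ik,ib)$ shows that this holds for every positive rational $a$, and hence for every real $a>0$. Letting $a\to\infty$ shows that $\ov P^{j+1}\cdot Z>0$. Maximizing over $a$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Let $U$ and $\kappa$ be as in Lemma \ref{lem:open}. If $\ell=0$, then $h_{\ov L}\geq\kappa h_{\ov A}\geq\kappa h_{\ov M}$ on $U$ and we are done. Assume that $\ell\geq1$, and fix a rational number $\tau$ with
$$0<\tau<\frac{\kappa}{2^n(n+1)}.$$
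We prove that $h_{\ov L}\geq\tau h_{\ov M}$ on $U$. Suppose instead that some $x\in U$ has $h_{\ov L}(x)<\tau h_{\ov M}(x)$. From now on, constants may depend on $x$.

\medskip
\noindent\textbf{Step I. Small sections vanish at $x$.}
Enlarge $K$ so that $x\in W(K)$. For rational $\epsilon>0$ put
$$\ov D_\epsilon=\ov L+\epsilon\ov A-\tau\ov M.$$
Choose $\epsilon_0\in(0,1)$ such that $\ov D_{\epsilon_0}$ has negative height at $x$, and let $\phi_v$ be its Green functions. Let $S'\supset S$ be a finite set of places outside which $x$ is integral.

For $v\notin S'$ take $\rho_v=\mu_v=0$. Then $p_v=\log^+\|y\|_v$, and $\phi_v(x)=0$ by \eqref{eq:growth}. For $v\in S'$ choose $\mu_v>\phi_v(x)$, close enough to $\phi_v(x)$ that $\theta=-\sum n_v\mu_v>0$. By continuity, we can then choose $\rho_v\geq0$ so large that $\phi_v\leq\mu_v$ wherever $q_v\leq1$. Where $q_v>1$, the function $1+\log^+\|y\|_v$ is at most a constant multiple of $p_v$. So \eqref{eq:growth} gives a positive integer $b_0$ with
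$$\phi_v\leq\mu_v+b_0\,p_v\qquad\text{on }W(\C_v)\text{, for all }v.$$
The Green functions of $\ov A$ are nonnegative. Hence, for $\epsilon\leq\epsilon_0$, a small section of $k\ov D_\epsilon$ on any subvariety satisfies \eqref{eq:small} with $b=kb_0$.

Moreover $p_v\leq\phi_{\ov A,v}+c_v$, for constants $c_v\geq0$ which vanish outside $S'$. The constant adelic divisor $(c_v)$ has the same intersection numbers as a real multiple of $\ov H_0$. So there is a $C_1$ with $\ov P^{j+1}\cdot Z\leq C_1\ov A^{j+1}\cdot Z$ for all subvarieties $Z\subset W$, where $j=\dim Z$.

By Lemma \ref{lem:schwarz}, if $x\in Z$, $j\geq1$, $\epsilon\leq\epsilon_0$, and $s$ is a nonzero small section of $k\ov D_\epsilon$ on $Z$, then
\begin{equation}\label{eq:vanish}
\frac1k\mult_x\dv(s)\geq\frac{\theta\,(\mult_xZ)^2}{4C_1\,\ov A^{j+1}\cdot Z}.
\end{equation}

\medskip
\noindent\textbf{Step II. A minimal dimension.}
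For a cycle $Z$ on $W$ of dimension $j\geq\max\{0,\ell-2\}$, put
$$\alpha(Z)=\ov A^{j+1}\cdot Z,\qquad
\beta(Z)=(\ov L+\ov M)^{j+2-\ell}\cdot\ov A^{\ell-1}\cdot Z.$$
Call such a $j$ \emph{critical} if there are a constant $C_2$ and a sequence of $j$-dimensional subvarieties $Z_i$ through $x$, not necessarily distinct, with
\begin{equation}\label{eq:critical}
\alpha(Z_i)\leq C_2\mult_xZ_i\qquad\text{and}\qquad\beta(Z_i)/\alpha(Z_i)\longrightarrow0.
\end{equation}
The hypothesis $\nu(\ov L+\ov M)=n+1-\ell$ gives $\beta(W)=0$, so $n$ is critical. Let $j$ be the least critical dimension, and fix $C_2$ and $Z_i$ as in \eqref{eq:critical}.

We cannot have $j=\ell-2$, because $\beta=\alpha$ in that dimension. So $j\geq\ell-1$. If $j=0$, then $\ell=1$ and $Z_i=\{x\}$. In that case $h_{\ov L}(x)+h_{\ov M}(x)=\beta(\{x\})=0$, so both heights vanish, contrary to the choice of $x$. Thus
$$j-1\geq\max\{0,\ell-2\}.$$
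We will reach a contradiction by showing that $j-1$ is critical.

\medskip
\noindent\textbf{Step III. A small section on $Z_i$.}
After discarding finitely many $i$, choose positive rationals $\epsilon_i\leq\epsilon_0$ with
$$\epsilon_i\to0\qquad\text{and}\qquad\beta(Z_i)\leq\epsilon_i^{\ell}\,\alpha(Z_i).$$
The variety $Z_i$ meets $U$ at $x$, so Lemma \ref{lem:open}(ii) gives
$$(\ov L+\epsilon_i\ov A)^{j+1}\cdot Z_i\geq\kappa\,\epsilon_i^\ell\,\alpha(Z_i).$$
By (A1), the number $\epsilon_i^a\,\ov L^{j-a}\cdot\ov A^a\cdot\ov M\cdot Z_i$ is at most $\epsilon_i^\ell\alpha(Z_i)$ if $a\geq\ell$, and at most $\beta(Z_i)$ if $a\leq\ell-1$. The binomial formula then gives
$$(\ov L+\epsilon_i\ov A)^j\cdot\ov M\cdot Z_i\leq2^j\,\epsilon_i^\ell\,\alpha(Z_i).$$
By the choice of $\tau$ and Proposition \ref{prop:YZ}(iii), some multiple $k_i\ov D_{\epsilon_i}$ has a nonzero small section $s_i$ on $Z_i$.

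\medskip
\noindent\textbf{Step IV. The descent.}
Let $\Gamma_i=k_i^{-1}\dv(s_i)$. This is an effective cycle of dimension $j-1$ with rational coefficients. Proposition \ref{prop:YZ}(ii) and (A1) give
$$\alpha(\Gamma_i)\leq2\alpha(Z_i),\qquad
\beta(\Gamma_i)\leq\beta(Z_i)+\epsilon_i\alpha(Z_i)\leq2\epsilon_i\,\alpha(Z_i).$$
By \eqref{eq:vanish} and \eqref{eq:critical},
$$\mult_x\Gamma_i\geq\frac{\theta}{4C_1C_2^2}\,\alpha(Z_i)>0.$$
With $C_3=16C_1C_2^2/\theta$, which does not depend on $i$, we obtain
$$\alpha(\Gamma_i)+\epsilon_i^{-1}\beta(\Gamma_i)\leq C_3\mult_x\Gamma_i.$$
Both sides are linear in the cycle. So some irreducible component $Y_i$ of $\Gamma_i$ satisfies the same inequality.

Since $\alpha(Y_i)>0$, the variety $Y_i$ passes through $x$, and $\alpha(Y_i)\leq C_3\mult_xY_i$. By (A3) we also have $\mult_xY_i\leq\alpha(Y_i)$, so $\beta(Y_i)/\alpha(Y_i)\leq C_3\epsilon_i\to0$. Thus $j-1$ is critical, which is the required contradiction.
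\end{proof}

\section{Proof of Theorem \ref{thm:zhang}}

We first prove the statement for an arbitrary nef adelic line bundle on a projective family.

\begin{prop}\label{prop:family}
Let $T$ be a variety. Let $X\subset T\times\P^N$ be closed and flat over $T$, with integral fibres of dimension $e$, and let $\ov L$ be nef on $X$. Then there are $\epsilon>0$ and $B\geq1$ such that, for every $t\in T$, some form of degree $B$ vanishes on
$$\Sigma_t=\{x\in X_t:\ h_{\ov L}(x)<\epsilon\,\ov L^{e+1}\cdot X_t\}$$
without vanishing identically on $X_t$.
\end{prop}

\begin{proof}
The conclusion persists when $\epsilon$ decreases or $B$ increases. By noetherian induction, it is enough to prove it over a dense open subset of $T$. So assume that $T$ is smooth and affine.

The $m$-th fibre power $X^m$ over $T$ is a variety of dimension $\dim T+me$. Let $\ov L_1,\dots,\ov L_m$ be the pullbacks of $\ov L$ from its factors, and put $\ov L^{[m]}=\ov L_1+\dots+\ov L_m$. Let $\ov M$ denote the Deligne pairing of Proposition \ref{prop:deligne}, as well as its pullbacks to the fibre powers.

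\medskip
\noindent\textbf{Step I.} The integers $\nu(\ov L^{[m]})-me$ are at most $\dim T+1$. Fix an $m\geq1$ at which they are maximal. We claim that
\begin{equation}\label{eq:stable}
\nu(\ov L^{[m]}+\ov M)=\nu(\ov L^{[m]}).
\end{equation}
The inequality $\geq$ is clear. For the other one, expand a power of $\ov L^{[m]}+\ov M$. We find integers $a,i\geq0$ with $a+i=\nu(\ov L^{[m]}+\ov M)$, and a nef bundle $\ov A$ on a dense open subset of $X^m$, such that
$$(\ov L^{[m]})^a\cdot\ov M^i\cdot\ov A^b>0,\qquad b=\dim X^m+1-a-i.$$
Each projection $X^{k+1}\to X^k$ is a base change of $X\to T$. Apply Proposition \ref{prop:deligne} to it over the smooth locus of $X^k$, for $m\leq k<m+i$. This shows that the positive number above equals
$$(\ov L^{[m]})^a\cdot\ov L_{m+1}^{\,e+1}\cdots\ov L_{m+i}^{\,e+1}\cdot\ov A^b,$$
computed on a dense open subset of $X^{m+i}$. Hence
$$\nu(\ov L^{[m+i]})\geq a+i(e+1)=\nu(\ov L^{[m]}+\ov M)+ie.$$
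By the choice of $m$, the left side is at most $\nu(\ov L^{[m]})+ie$. This proves \eqref{eq:stable}.

\medskip
\noindent\textbf{Step II.} By Theorem \ref{thm:height}, there are $C>0$ and a dense open set $U\subset X^m$ such that
$$\ov L^{e+1}\cdot X_t\leq C\big(h_{\ov L}(x_1)+\dots+h_{\ov L}(x_m)\big)
\qquad\text{for }(t;x_1,\dots,x_m)\in U.$$
Take $\epsilon=1/(mC)$. Then $\Sigma_t^m$ is disjoint from $U$ for every $t$.

We finish as in \cite[Lemma 4.3]{GGK21}. Choose a polynomial $\Phi(t;x_1,\dots,x_m)$ with coefficients in $\mathcal O(T)$, homogeneous of some degree $B\geq1$ in each $x_i$, which vanishes on $X^m\setminus U$ but not on all of $X^m$. Shrink $T$ so that $\Phi$ is not identically zero on any $X_t^m$.

Fix $t$. Let $k\geq0$ be maximal such that $\Phi(t;x_1,\dots,x_m)\neq0$ for some $x_1,\dots,x_k\in\Sigma_t$ and $x_{k+1},\dots,x_m\in X_t$. Since $\Phi$ vanishes on $\Sigma_t^m$, we have $k<m$. The form
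$$z\longmapsto\Phi(t;x_1,\dots,x_k,z,x_{k+2},\dots,x_m)$$
is nonzero at $x_{k+1}$, and it vanishes on $\Sigma_t$ by the maximality of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zhang}]
Integral subvarieties of $\P^N$ of degree at most $D$ have finitely many Hilbert polynomials, and they form open subsets of the corresponding Hilbert schemes. So the triples $(f,g,Z)$ in the theorem are parametrized by finitely many varieties $T$, over each of which the subvarieties $Z$ form a flat family $X\subset T\times\P^N$. Apply Proposition \ref{prop:family} to the restriction of $\ov L_f+\ov L_g$ to each $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MM}]
We use induction on $\dim Z$, for all $D$ at once. If $\hat h_{f,g}(Z)=0$, take $Y_1=Z$. Otherwise Theorem \ref{thm:zhang} places the common preperiodic points of $Z$ in a proper intersection of $Z$ with a hypersurface of degree $B$. This intersection is empty if $Z$ is a point. In general it has at most $BD$ components, each of degree at most $BD$, and the induction hypothesis applies to them.
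\end{proof}

\begin{rmk}
Proposition \ref{prop:family} applies to any projective family of polarized dynamical systems. So the same proof gives Corollary \ref{cor:MM} for subvarieties of bounded degree in such a family. Examples are the split maps of $(\P^1)^N$ of a given degree, and a polarized abelian scheme with its N\'eron--Tate height.
\end{rmk}

\section{Proof of Theorem \ref{thm:main}}

For endomorphisms $f$ and $g$ of $\P^N_{\Qb}$ of degree at least two, write $\langle f,g\rangle=\hat h_{f,g}(\P^N)$. The next lemma is implicit in \cite{YZ17}. We deduce it from the statements recalled above.

\begin{lem}\label{lem:zero}
If $\langle f,g\rangle=0$, then $\Prep(f)=\Prep(g)$.
\end{lem}

\begin{proof}
The hypothesis gives $\nu(\ov L_f+\ov L_g)\leq N$. Also $\nu(\ov L_f)\geq N$, because $\ov L_f^N\cdot\ov H_0>0$. By Theorem \ref{thm:height}, $\hat h_g\leq C\hat h_f$ on a dense open set. Every $f$-preperiodic point of this set is then $g$-preperiodic, and Theorem \ref{thm:YZ17} applies.
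\end{proof}

Now let $f$ and $g$ be defined over $\C$. Let $R\subset\C$ be a finitely generated $\Qb$-algebra containing their coefficients and the inverses of their resultants, and put $T=\Spec R$. Each $t\in T(\Qb)$ gives endomorphisms $f_t$ and $g_t$ over $\Qb$ of the same degrees as $f$ and $g$.

\begin{lem}\label{lem:prep}
Let $x\in\P^N(R)$. If $x_t\in\Prep(g_t)$ for every $t\in T(\Qb)$, then $x\in\Prep(g)$.
\end{lem}

\begin{proof}
Define $\psi_n:T\to\P^N$ by $\psi_n(t)=g_t^n(x_t)$. By \eqref{eq:CS}, $h(\psi_n(t))\leq Ch_T(t)$ for all $n$ and $t$. Let $\Gamma\subset T$ be an irreducible curve. Letting $h_T(t)\to\infty$ along $\Gamma$, we see that $\psi_n^*\mathcal O(1)$ has degree at most $C\deg\Gamma$ on the smooth projective model of $\Gamma$. So if $\psi_n$ and $\psi_{n'}$ agree at more than $2C\deg\Gamma$ points of $\Gamma$, they agree on all of $\Gamma$.

Choose a finite linear projection $\lambda:T\to\A^k$, where $k=\dim T$, and a finite set $\Omega\subset\Q$ with $|\Omega|>2C\deg T$. The set $\lambda^{-1}(\Omega^k)$ is finite and each $x_t$ has a finite orbit. Hence $\psi_n=\psi_{n'}$ on $\lambda^{-1}(\Omega^k)$ for some $n\neq n'$.

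Every component of the preimage under $\lambda$ of a line is a curve of degree at most $\deg T$ which maps onto that line. Using lines parallel to the axes and induction on $i$, we get $\psi_n=\psi_{n'}$ on $\lambda^{-1}(\A^i\times\Omega^{k-i})$. For $i=k$ this says that $g^n(x)=g^{n'}(x)$.
\end{proof}

\begin{lem}\label{lem:dense}
If $\Prep(f)\neq\Prep(g)$, then there is a $\gamma>0$ such that the points $t\in T(\Qb)$ with $\langle f_t,g_t\rangle\geq\gamma\,h_T(t)$ are Zariski dense in $T$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:deligne}, there is a nef adelic line bundle $\ov M$ on a dense affine open set $W\subset T$ with $h_{\ov M}(t)=\langle f_t,g_t\rangle$.

Suppose that $\nu(\ov M)=0$. Theorem \ref{thm:height} with $\ov L=0$ shows that $h_{\ov M}$ vanishes on a dense open set $U$. By Lemma \ref{lem:zero}, $\Prep(f_t)=\Prep(g_t)$ for all $t\in U$. Given $x\in\Prep(f)$, choose a finitely generated $R$-algebra $R'\subset\C$ such that $x\in\P^N(R')$ and $\Spec R'$ maps into $U$. Lemma \ref{lem:prep}, applied to $R'$, gives $x\in\Prep(g)$. By symmetry $\Prep(f)=\Prep(g)$, a contradiction.

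Thus $\nu(\ov M)\geq1$. Shrink $W$ as in \S\ref{sec:affine} and apply Lemma \ref{lem:open}(i) to $\ov M$. We get a set $I$ with $|I|\leq\dim W$ such that
$$h_{\ov M}+h_{\ov H}\geq\kappa\,h_{\ov A}$$
on a dense open set. On $W$, the function $h_T$ is at most a constant multiple of $h_{\ov A}$. So it suffices to show that the points with $h_{\ov H}\leq\frac\kappa2h_{\ov A}$ are Zariski dense. Put $J=I\setminus\{0\}$, and consider the map $\eta=(y_i)_{i\in J}:W\to\A^J$.

\noindent\textbf{Case I.} Suppose that $\eta$ is generically finite onto its image. Then $J=I$, $|J|=\dim W$, and $\eta$ is dominant. The points at which every coordinate of $\eta$ is a root of unity are Zariski dense, and $h_{\ov H}$ vanishes there.

\noindent\textbf{Case II.} Otherwise, every component of every nonempty fibre of $\eta$ has positive dimension. On such a component $h_{\ov H}$ is constant, while $h_{\ov A}$ is unbounded on each of its dense open subsets. Again the required points are Zariski dense.
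\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\epsilon$ and $B$ be given by Theorem \ref{thm:zhang} with $D=1$. For a finite set $\mathcal C$ of rational self-maps of $\P^N_\C$ and an integer $n_0\geq1$, let $\Sigma(\mathcal C,n_0)$ consist of the common preperiodic points of $f$ and $g$, together with the solutions of \eqref{eq:zeros} with $c\in\mathcal C$ and $m,n\geq n_0$.

\medskip
\noindent\textbf{Step I.} We choose $n_0$ for a given $\mathcal C$. Write each $c\in\mathcal C$ as a tuple of coprime forms, of degree at most $e$ say. Take $R$ as above, containing also the coefficients of these forms, and let $\gamma$ be given by Lemma \ref{lem:dense}.

Whenever the forms of $c_t$ do not all vanish at $z\in\P^N(\Qb)$, we have $h(c_t(z))\leq e\,h(z)+O(h_T(t))$. By \eqref{eq:CS}, there is a constant $C$, independent of $t$ and $z$, with
$$\hat h_{f_t}(c_t(z))\leq e\,\hat h_{f_t}(z)+C\,h_T(t),$$
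and likewise for $g_t$. If $f_t^m(z)=c_t(z)$ with $m\geq n_0$, the left side is at least $2^{n_0}\hat h_{f_t}(z)$.

Choose $n_0$ with $2^{n_0}>e+2C/(\epsilon\gamma)$. Then, whenever $f_t^m(z)=g_t^n(z)=c_t(z)$ with $m,n\geq n_0$,
\begin{equation}\label{eq:final}
\hat h_{f_t}(z)+\hat h_{g_t}(z)\leq\frac{2C}{2^{n_0}-e}\,h_T(t)<\epsilon\gamma\,h_T(t).
\end{equation}
Common preperiodic points of $f_t$ and $g_t$ also satisfy \eqref{eq:final}.

\medskip
\noindent\textbf{Step II.} We show that a nonzero form of degree $B$ vanishes on $\Sigma(\mathcal C,n_0)$. Suppose not. Then there are points $x_1,\dots,x_k\in\Sigma(\mathcal C,n_0)$, with $k=\binom{N+B}{N}$, at which the matrix of monomials of degree $B$ has determinant $\Delta\neq0$.

Scale each $x_i$ to have a coordinate equal to $1$. Let $R'\subset\C$ be generated over $R$ by the coordinates of the $x_i$, by $\Delta^{-1}$, and, for each $x_i$ which is a solution of \eqref{eq:zeros}, by the inverse of a nonzero coordinate of the corresponding $c(x_i)$.

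The image of $\Spec R'\to T$ contains a dense open set. By Lemma \ref{lem:dense}, some $\Qb$-point of $\Spec R'$ lies over a point $t$ with $\langle f_t,g_t\rangle\geq\gamma h_T(t)$. Let $z_1,\dots,z_k$ be the specializations of the $x_i$ at this point. They satisfy the specialized equations, so \eqref{eq:final} gives
$$\hat h_{f_t}(z_i)+\hat h_{g_t}(z_i)<\epsilon\,\langle f_t,g_t\rangle\qquad(1\leq i\leq k).$$
By Theorem \ref{thm:zhang} with $Z=\P^N$, a nonzero form of degree $B$ vanishes at all the $z_i$. This is impossible, since the unit $\Delta$ specializes to a nonzero number.

\medskip
\noindent\textbf{Step III.} It remains to make the hypersurface independent of $c$. Let $V(\mathcal C)$ be the vector space of forms of degree $B$ which vanish on $\Sigma(\mathcal C,n_0)$ for some $n_0$. By Step II it is nonzero, and clearly
$$V(\mathcal C\cup\mathcal C')\subset V(\mathcal C)\cap V(\mathcal C').$$
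Choose $\mathcal C_0$ for which $\dim V(\mathcal C_0)$ is minimal. Then, for every rational map $c$,
$$V(\mathcal C_0)=V(\mathcal C_0\cup\{c\})\subset V(\{c\}).$$
Any nonzero form in $V(\mathcal C_0)$ defines the required hypersurface $Y$.
\end{proof}

\end{document}
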